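# The sharp effective Bogomolov conjecture for tori and abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Amoroso and David that the essential minimum of a transverse subvariety of a torus is at least a constant divided by its obstruction index. We also prove the analogous statement for every abelian variety. In both cases the constant depends only on the ambient dimension, and does so polynomially. It follows that irreducible integer polynomials whose Newton polytope has dimension at least two have Mahler measure bounded below by an absolute positive constant.

## 1. Introduction

Varieties are defined over $\overline{\mathbb Q}$. Let $G$ be either the torus $\mathbb G_m^n\subset\mathbb P^n$ with the Weil height $h$, or an abelian variety of dimension $n$ with a symmetric ample line bundle $L$ and its Néron–Tate height $\hat h_L$. The *essential minimum* $\operatorname{ess}(X)$ of an irreducible subvariety $X\subset G$ is the infimum of the $\eta$ such that the points of height at most $\eta$ are Zariski dense in $X$.

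A *coset* is a translate of a connected algebraic subgroup. Let $\langle X\rangle$ be the smallest coset containing $X$, and call $X$ *transverse* if $\langle X\rangle=G$. If $X$ is not a coset, its *obstruction index* $\omega(X)$ is the least degree of an effective divisor of $\langle X\rangle$ containing $X$.

Sombra [So] computed the successive minima of projective toric varieties and asked about the gap separating torsion subvarieties from the others. By the theorems of Ullmo and Zhang, $\operatorname{ess}(X)>0$ unless $X$ is a torsion coset. The effective Bogomolov problem asks for the size of this gap when $X$ is not a coset. For tori, Amoroso and David [AD, Conj. 1.2] (see also [PS]) conjectured that
$$\operatorname{ess}(X)\ \ge\ c(n)\,\frac{\deg\langle X\rangle}{\omega(X)}.\tag{1.1}$$
For the abelian analogue, which goes back to David and Philippon, see [CVV] and [CL, Conj. 3.8].

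### Previous results

* For tori, Amoroso and David [AD] proved (1.1) for transverse $X$ up to a power of $\log(3\omega(X))$. Amoroso and Viada [AV] gave an explicit version with a much smaller power.
* For abelian varieties, Galateau [Ga] proved it for transverse $X$ up to a power of $\log(3\deg X)$. His constant depends on the abelian variety, which is assumed to have a positive density of ordinary primes. Checcoli, Veneziano and Viada [CVV] treated non-transverse $X$ under the same hypothesis.
* Without that hypothesis, David and Philippon [DP] obtained a bound by a large negative power of $\deg X$, with a constant depending on the abelian variety.
* Gao, Ge and Kühne [GGK] (see also [LLY]) obtained bounds uniform in the abelian variety, with no explicit dependence on $n$ or $\deg X$. Yu, Yuan and Zhou [YYZ] obtained explicit bounds for curves in their Jacobians.

### New results

For a polytope $\Delta\subset\mathbb R^n$ we use, as in [So], the height
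$$h_\Delta(x)=\sum_v n_v\max_{m\in\Delta}\langle m,\log|x|_v\rangle ,\qquad n_v=\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]},\quad x\in\mathbb G_m^n(K).$$
It is monotone, Minkowski additive and translation invariant in $\Delta$. A subscript on $\operatorname{ess}$ indicates the height used.

Below, $\kappa$ denotes an absolute, effectively computable constant.

**Theorem A.** *Let $X\subset G$ be irreducible.*

1. *Let $G=\mathbb G_m^n$. If a Laurent polynomial $F$ with Newton polytope $\Delta$ vanishes on $X$ but not on $\langle X\rangle$, then $\operatorname{ess}_\Delta(X)\ge(2n)^{-\kappa}$.*
2. *Let $G$ be an abelian variety. If an effective divisor $D$ contains $X$ but not $\langle X\rangle$, and $t>0$ is a real number such that $tL-D$ is nef, then $\operatorname{ess}_L(X)\ge(2n)^{-\kappa}/t$.*

**Theorem B.** *Suppose $X\subset G$ is irreducible and not a coset, and put $V=\langle X\rangle$. Then*
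$$\operatorname{ess}(X)\ \ge\ (2n)^{-\kappa}\max\left\{\frac{\deg V}{\omega(X)},\ \Big(\frac{\deg V}{\deg X}\Big)^{1/(\dim V-\dim X)}\right\}.$$

This proves (1.1) and its abelian analogue, with no logarithmic loss, no hypothesis on reduction, and a constant independent of $(G,L)$. The dependence on $\omega$ is optimal: for a proper transverse $X$, the product $\omega\cdot\operatorname{ess}$ stays bounded on the components of $[N]^{-1}X$ as $N\to\infty$.

**Theorem C.** *There is an absolute constant $c>0$ with the following property. Every irreducible $P\in\mathbb Z[x_1,\dots,x_n]$ whose Newton polytope has dimension at least $2$ has logarithmic Mahler measure $m(P)\ge c$.*

Theorem C answers Lehmer's question for irreducible polynomials that do not reduce to one variable. We prove nothing about the one-variable problem. Nor do we count the exceptional small points, or obtain the growth with the Faltings height found in [GGK].

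### Method

We reduce to a curve with many small points. The arithmetic Hodge index theorem shows that the local distribution of its tangent directions is nearly constant. Stokes' theorem then makes its canonical measure nearly invariant under small translations. A heat flow adds up these estimates over all scales, and the sum converges. So the measure is close to Haar measure at a scale at which no divisor of the given degree can be equidistributed.

Comparing canonical measures by means of difference maps is the idea of Ullmo and Zhang [U, Z2]. Measuring equidistribution by Dirichlet energy follows Favre and Rivera-Letelier [FR]. The Hodge index theorem on powers of a curve was used for Jacobians by Zhang, de Jong and Wilms; see [YYZ].

## 2. Arithmetic tools

We write $a\lesssim b$ if $a\le(2n)^c\,b$ for an absolute effective constant $c$.

Fix a sufficiently large totally imaginary number field $K$ over which the data are defined. For each infinite place choose a complex embedding $\sigma$, and let $\mathbb E$ denote the average over these $\sigma$. Functions and measures come in families indexed by $\sigma$, and we usually omit the index. A norm of a family means the maximum over $\sigma$. We write $\mu(\varphi)=\int\varphi\,d\mu$.

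Put $dd^c=\frac i\pi\partial\bar\partial$. On a Riemann surface $d^c=\frac1{2\pi}{*d}$, and we set $\|\alpha\|^2=\frac1{2\pi}\int\alpha\wedge*\bar\alpha$ for $1$-forms. Thus $\|d\varphi\|^2=\int d\varphi\wedge d^c\varphi$ for real $\varphi$.

We use adelic line bundles, with intersection numbers divided by $[K:\mathbb Q]$. Canonically metrized ample bundles on toric varieties, symmetric ample ones on abelian varieties, and their pull-backs are nef. Intersection numbers of nef adelic bundles are nonnegative. We need three standard results.

**(Z) Zhang's inequalities** [Z1]. If $\bar L$ is nef and $L$ is ample on a projective variety $Y$ of dimension $r$, then
$$\operatorname{ess}(Y)\le \bar L^{r+1}/L^r\le(r+1)\operatorname{ess}(Y).$$

**(I) The induction formula** [CLT]. For nef $\bar L_i$ and a nonzero section $s$ of $L_0$,
$$\bar L_0\cdots\bar L_r=(\bar L_1\cdots\bar L_r)|_{\operatorname{div}s}-\sum_vn_v\int\log\|s\|_v\,c_1(\bar L_1)\cdots c_1(\bar L_r).$$

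**(H) The Hodge index theorem** [YZ]. Let $\bar M$ be an integrable adelic $\mathbb Q$-bundle. On a smooth projective curve, $\deg M=0$ implies $\bar M^2\le0$. On a smooth projective surface, if $\bar N$ is nef, $N$ is big and $M\cdot N=0$, then $\bar M^2\bar N\le0$.

The trivial bundle with metric $e^{-\varphi}$ at the infinite places satisfies the hypothesis of (H), for any smooth real $\varphi$. Cauchy–Schwarz therefore gives
$$\Big(\mathbb E\int\varphi\,c_1(\bar M)c_1(\bar N)\Big)^2\le(-\bar M^2\bar N)\ \mathbb E\int d\varphi\wedge d^c\varphi\wedge c_1(\bar N).\tag{2.1}$$
The same holds on a curve with $\bar N$ omitted.

**Lemma 2.1.** *Let $\bar P,\bar Q$ be nef adelic $\mathbb Q$-bundles of degree $1$ on a smooth projective curve, with curvature measures $\mu_P,\mu_Q$. Suppose that infinitely many points have both heights at most $\varepsilon$. Then $\bar P\bar Q\le4\varepsilon$, and for smooth real $\varphi$,*
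$$\mathbb E|\mu_P(\varphi)-\mu_Q(\varphi)|\le\sqrt{8\varepsilon}\,\|d\varphi\|.$$

*Proof.* By (Z), $(\bar P+\bar Q)^2\le8\varepsilon$. Hence $-(\bar P-\bar Q)^2\le2\bar P\bar Q\le8\varepsilon$. Apply (2.1) to $\bar P-\bar Q$ and the family $\pm\varphi_\sigma$, with suitable signs. ∎

## 3. Equidistribution on abelian varieties

Let $A$ be an abelian variety of dimension $n$. We represent classes in $\mathrm{NS}(A)_{\mathbb R}$ by symmetric bundles with their canonical metrics. Heights and curvature forms are then linear in the class, and nef classes have nonnegative height. Let $H_L$ denote the Hermitian form of $L$ on $\operatorname{Lie}A_\sigma$.

The *standard Gaussian* of a Euclidean space has independent $N(0,1)$ coordinates in a real orthonormal basis. Haar measures have mass $1$.

**Theorem 3.1.** *Let $C$ be a smooth projective curve and $\iota:C\to A$ a morphism with transverse image. Let $L\in\mathrm{NS}(A)_{\mathbb R}$ be ample and $0<\eta\le1$. Suppose that $\hat h_L(\iota p)\le\eta$ for infinitely many $p$.*

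*Put $\mu=\iota^*c_1(\bar L)/\deg\iota^*L$, and let $\gamma$ be the standard Gaussian of $H_L$. Then for all Borel functions $f_\sigma:A_\sigma\to[0,1]$,*
$$\mathbb E\Big|\mu(f*\gamma)-\int f\,d\mathrm{Haar}\Big|\lesssim\eta^{1/4}.$$

*Proof.* **Step 1: coordinates.** The homomorphism $u:\operatorname{Jac}C\to A$ induced by $\iota$ is surjective, so invariant $1$-forms pull back injectively to $C$. By simultaneous diagonalization there are linear coordinates $w_k$ on $\operatorname{Lie}A_\sigma$ and numbers $\lambda_1\ge\dots\ge\lambda_n>0$ such that
$$H_L=\sum_k\lambda_k|w_k|^2,\qquad \int_CT_{kl}=\delta_{kl},\quad\text{where } T_{kl}=\tfrac i2\iota^*(dw_k\wedge d\bar w_l).$$

Let $\Theta$ be the principal polarization of the Jacobian. Its curvature is $\frac i2\sum\omega_j\wedge\bar\omega_j$, for any basis of holomorphic forms orthonormal for $\frac i2\int_C\omega\wedge\bar\omega'$. Hence the Rosati-symmetric element
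$$\alpha=u\,\phi_\Theta^{-1}\,\hat u\,\phi_L\in\operatorname{End}(A)_{\mathbb R}$$
acts on $\operatorname{Lie}A_\sigma$ as $\operatorname{diag}(\lambda_k)$. In particular the $\lambda_k$ do not depend on $\sigma$.

Fix one of them, say $\lambda$, and let $r$ be the number of $k$ with $\lambda_k\ge\lambda$. Choose a real polynomial $g$ with $g(\lambda_k)=1/\lambda_k$ for $k\le r$ and $g(\lambda_k)=0$ for $k>r$. The class $B\in\mathrm{NS}(A)_{\mathbb R}$ defined by $\phi_B=\phi_L\,g(\alpha)$ has $H_B=\sum_{k\le r}|w_k|^2$ for every $\sigma$.

Both $B$ and $L-\lambda B$ are nef. So our points satisfy $\hat h_B\le\varepsilon:=\eta/\lambda$.

Put $b=\sum_{k\le r}T_{kk}$. Since $\deg\iota^*B=r$ and $\deg\iota^*L\ge\lambda$, Lemma 2.1 gives
$$\mathbb E|b(\varphi)/r-\mu(\varphi)|\le\sqrt{8\varepsilon}\,\|d\varphi\|.\tag{3.1}$$
Here and in Step 2, the inequalities for real classes follow by continuity from those for ample rational classes.

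**Step 2: the Hodge index theorem on $C\times C$.** For $k,l\le r$ put $R_{kl}=T_{kl}-\delta_{kl}b/r$. We claim that for smooth real $\varphi$,
$$\mathbb E\sum_{k,l\le r}|R_{kl}(\varphi)|^2\le4r^{3/2}\varepsilon^{1/2}\|\varphi\|_\infty\|d\varphi\|.\tag{3.2}$$
This is trivial for $r=1$, so let $r\ge2$.

Let $\bar N_\pm$ be the pull-back of $\bar B$ by $(x,y)\mapsto\iota x\pm\iota y$. By the parallelogram law, $\bar N_\pm=\bar S\pm\bar P$, where $\bar S$ is the sum of the pull-backs of $\iota^*\bar B$ from the two factors. Writing $\omega_k=\iota^*dw_k$, we have
$$c_1(\bar P)=\tfrac i2\sum_{k\le r}\big(\omega_k(x)\wedge\bar\omega_k(y)+\omega_k(y)\wedge\bar\omega_k(x)\big).$$
Consequently
$$c_1(\bar S)^2=2b(x)b(y),\qquad c_1(\bar S)c_1(\bar P)=0,\qquad c_1(\bar P)^2=-2\sum_{k,l\le r}T_{kl}(x)T_{lk}(y).$$
Thus $N_+^2=2r(r-1)>0$, and $N_+$ is big. Put $\bar M=\bar P-(P^2/S^2)\bar S=\bar P+\bar S/r$. Then $M\cdot N_+=0$, and
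$$c_1(\bar M)c_1(\bar N_+)=-2\sum_{k,l\le r}R_{kl}(x)R_{lk}(y).$$

We have $\bar M=\frac{r+1}{2r}\bar N_+-\frac{r-1}{2r}\bar N_-$. Pairs of our points are Zariski dense and have $\bar S$-height at most $2\varepsilon$. Nefness and (Z) give
$$-\bar M^2\bar N_+\le\tfrac12\bar N_+^2\bar N_-\le\tfrac16(2\bar S)^3\le16r^2\varepsilon .$$

Apply (2.1) to the function $\varphi(x)\varphi(y)$. The integral on the left is $-2\sum|R_{kl}(\varphi)|^2$. Since $c_1(\bar N_+)\le2c_1(\bar S)$, the integral on the right is at most $4r\|\varphi\|_\infty^2\|d\varphi\|^2$. This proves (3.2).

The left side of (3.1) is also at most $2\|\varphi\|_\infty$. Take the geometric mean of its two bounds and combine with (3.2), choosing $\lambda=\min(\lambda_k,\lambda_l)$. For all $k,l\le n$ we get
$$\mathbb E|T_{kl}(\varphi)-\delta_{kl}\mu(\varphi)|\lesssim\Big(\frac{\eta}{\min(\lambda_k,\lambda_l)}\Big)^{1/4}\big(\|\varphi\|_\infty\|d\varphi\|\big)^{1/2}.\tag{3.3}$$
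This extends to complex $\varphi$ by taking real and imaginary parts.

**Step 3: heat flow.** For $\tau>0$ put $t_k=\min(\lambda_k,\tau)$. Let $f_\tau$ be the convolution of $f$ with the standard Gaussian of $\sum t_k|w_k|^2$. Then $f_\tau=f*\gamma$ for $\tau\ge\lambda_1$, and $f_\tau\to\int f\,d\mathrm{Haar}$ uniformly as $\tau\to0$.

Put $\varphi_{kl}=\partial^2f_\tau/\partial w_k\partial\bar w_l$. For $\tau\notin\{\lambda_k\}$ the heat equation reads
$$\tau\,\partial_\tau f_\tau=-\frac2\tau\sum_{l:\,\lambda_l>\tau}\varphi_{ll}.$$
Stokes' theorem on $C$, applied to $(\partial f_\tau/\partial\bar w_l)\,d\bar w_l$, gives $\sum_kT_{kl}(\varphi_{kl})=0$. Therefore
$$\mu(\varphi_{ll})=-\sum_k(T_{kl}-\delta_{kl}\mu)(\varphi_{kl}).$$

In the coordinates $\sqrt{t_k}\,w_k$, each partial derivative of $f_\tau$ of order at most $3$ is bounded by an absolute constant, as one sees by differentiating the Gaussian density. Also $\|\iota^*dw_k\|\le1$. Hence
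$$\|\varphi_{kl}\|_\infty\lesssim\sqrt{t_k\tau},\qquad\|d\varphi_{kl}\|\lesssim\tau\sqrt{t_k}.$$
By (3.3),
$$\mathbb E|\tau\,\partial_\tau\mu(f_\tau)|\lesssim\sum_{l:\,\lambda_l>\tau}\sum_k\Big(\frac{t_k}\tau\Big)^{1/2}\Big(\frac{\eta\tau}{\min(\lambda_k,\lambda_l)}\Big)^{1/4}\lesssim\eta^{1/4}\sum_k\min\Big(\frac\tau{\lambda_k},\frac{\lambda_k}\tau\Big)^{1/4}.$$
For the last inequality, treat the cases $\lambda_k\ge\tau$ and $\lambda_k<\tau$ separately. Each term of the last sum has integral $8$ against $d\tau/\tau$ on $(0,\infty)$. Integrating proves the theorem. ∎

## 4. Equidistribution on tori

On $(\mathbb C^*)^n$ write $\log z=\xi+i\theta$. For $m\in\mathbb R^n$ put $\xi_m=\langle m,\xi\rangle$.

**Theorem 4.1.** *Let $C$ be a smooth projective curve and $z:C\dashrightarrow\mathbb G_m^n$ a rational map with transverse image, undefined exactly on the finite set $\Sigma$. Let $q$ be a Euclidean norm on $\mathbb R^n$, with dual norm $q^*$, and let $0<\eta\le1$. Suppose that infinitely many $p$ satisfy*
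$$2h(z^m(p))\le\eta\,q(m)\quad\text{for all }m\in\mathbb Z^n.$$
*Let $\gamma$ be the standard Gaussian of $q^*$. Then there are probability measures $\mu_\sigma$ on $C_\sigma\smallsetminus\Sigma$ such that $\mathbb E\,\mu(q^*(\xi))\lesssim\eta$ and, for all Borel functions $f_\sigma:(S^1)^n\to[0,1]$,*
$$\mathbb E\Big|\mu\big((f*\gamma)(\theta)\big)-\int f\,d\mathrm{Haar}\Big|\lesssim\eta^{1/4}.$$

*Proof.* The map $z$ is proper on $C\smallsetminus\Sigma$. The vectors $v_s=\operatorname{ord}_s(z)\in\mathbb Z^n$, for $s\in\Sigma$, are nonzero. They span $\mathbb R^n$ by transversality. Put
$$d(m)=\sum_s|\langle m,v_s\rangle|.$$

**Step 1: coordinates.** There is a Euclidean norm $|\cdot|$ for which
$$\sum_s v_s\otimes v_s/|v_s|=\mathrm{Id}.\tag{4.1}$$
This is Lewis's position [Le]. To obtain it, minimize $\sum_s|gv_s|$ over $g\in\mathrm{SL}_n(\mathbb R)$, differentiate at the minimum, and rescale.

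Denote the dual norm also by $|\cdot|$. From (4.1) we get $\sum|v_s|=n$ and $|m|\le d(m)\le n|m|$.

Choose a basis $e_1,\dots,e_n$ of the space of real characters that is orthonormal for $|\cdot|$ and orthogonal for $q$. Write $q(e_k)=1/\lambda_k$, with $\lambda_1\ge\dots\ge\lambda_n$, and set $\lambda_{n+1}=0$. From now on $\xi_k=\langle e_k,\xi\rangle$ and $\theta_k=\langle e_k,\theta\rangle$, so that $q^*(\xi)^2=\sum\lambda_k^2\xi_k^2$. None of these choices involves $\sigma$.

Let $M_j$ be the span of $e_1,\dots,e_j$, and put $\varepsilon_j=\eta/\lambda_j$. For $m\in M_j$ we have $\eta\,q(m)\le\varepsilon_jd(m)$.

**Step 2: arithmetic estimates.** Let $\psi$ be convex on $\mathbb R$ with $\psi(x)=|x|+O(1)$. Then $\psi(\xi_m)$ is subharmonic on $C\smallsetminus\Sigma$. It equals $-|\langle m,v_s\rangle|\log|y|+O(1)$ in a local coordinate $y$ at $s$. So $dd^c\psi(\xi_m)$ has mass $d(m)$ on $C\smallsetminus\Sigma$.

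In particular $\nu_m=dd^c|\xi_m|$ has mass $d(m)$. Taking $\psi''=t\,\mathbf 1_{[-1/t,1/t]}$ gives
$$\int_{|\xi_k|\le1/t}d\xi_k\wedge d^c\xi_k=d(e_k)/t\le n/t.\tag{4.2}$$

Set $\mu=\nu_{e_1}/d(e_1)$. We claim that for $m,m'\in M_j$ and real $\varphi\in C_c^\infty(C\smallsetminus\Sigma)$,
$$\mathbb E|\nu_m(\varphi)-d(m)\mu(\varphi)|\le d(m)\sqrt{8\varepsilon_j}\,\|d\varphi\|,\tag{4.3}$$
$$\mathbb E\,\nu_{m'}(|\xi_m|)\le4\varepsilon_j\,d(m)d(m').\tag{4.4}$$

For a nonzero integer vector $m$, let $\bar L_m$ be the pull-back of the canonically metrized $\mathcal O(2)$ by $z^m:C\to\mathbb P^1$. It has degree $d(m)$, height $2h(z^m)$ and curvature $\nu_m$. The pull-back of the section $X_0X_1$ has norm $\exp(-|\log|z^m|_v|)\le1$ at every place. So (I) gives
$$\mathbb E\,\nu_{m'}(|\xi_m|)\le\bar L_m\bar L_{m'}.$$

Apply Lemma 2.1 to $\bar L_m/d(m)$ and $\bar L_{m'}/d(m')$, with
$$\varepsilon=\eta\max\{q(m)/d(m),\,q(m')/d(m')\}.$$
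The resulting inequalities extend to rational $m,m'$ by homogeneity. They extend to real $m,m'$ because $\nu_m$ is vaguely continuous in $m$ and $\nu_{m'}(|\xi_m|)$ is lower semicontinuous. This proves (4.3) and (4.4).

In particular $\mathbb E\,\mu(\lambda_k|\xi_k|)\le4n\eta$ for every $k$, which gives the first assertion of the theorem.

**Step 3: approximate invariance.** Fix $\tau>0$ and put $t_k=\min(\lambda_k,\tau)$. Call a smooth real function $u$ on $(\mathbb C^*)^n$ *adapted* if

* it is supported in $U=\{|t_k\xi_k|\le1\text{ for all }k\}$, and
* its partial derivatives of order at most $2$ in the coordinates $t_k\xi_k,\ t_k\theta_k$ are bounded by an absolute constant.

Put $u_k=\partial u/\partial\theta_k$ and $u'_k=\partial u/\partial\xi_k$. On $C$ we have $d\theta_k=*d\xi_k$, so (4.2) gives
$$\|du_k\|+\|du_k'\|\lesssim t_k\sum_i\sqrt{t_i}\lesssim t_k\sqrt\tau.\tag{4.5}$$
We claim that for adapted $u$ and $l\le j\le n$,
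$$\tau^{-1}\,\mathbb E|\mu(u_l)|\lesssim\sqrt{\eta\tau/\lambda_j}+\sqrt{\lambda_{j+1}/\tau}.\tag{4.6}$$

For a vector $x$, write $x'$ for its first $j$ coordinates. By (4.1), the matrix $Q=\sum_{v_s'\ne0}v'_s\otimes v'_s/|v'_s|$ satisfies $Q\ge\mathrm{Id}$. So $a=Q^{-1}e_l$ has $|a|\le1$. For $\beta>0$ put
$$\rho=(|\xi'|^2+\beta^2)^{1/2},\qquad\phi=\langle a,\xi'\rangle/\rho .$$

Then $|\phi|\le1$. Also $d\phi=\langle Ha,d\xi'\rangle$, where $H$ is the Hessian of $\rho$ as a function of $\xi'$, and $0\le H\le1/\rho$. Since $\xi'$ is harmonic on $C\smallsetminus\Sigma$, Cauchy–Schwarz for $H$ gives
$$d\phi\wedge d^c\phi\le\rho^{-1}dd^c\rho.\tag{4.7}$$

On $C$ the identity $d(du)=0$ reads
$$\sum_k\Big(du_k\wedge d^c\xi_k+\frac1{2\pi}\,du'_k\wedge d\xi_k\Big)=0.$$
Multiply it by $\phi$ and integrate. For $k\le j$, Stokes' theorem gives
$$\int\phi\,du_k\wedge d^c\xi_k=-\int u_k\,dd^c(\xi_k\phi)-\int\xi_k\,du_k\wedge d^c\phi,$$
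$$\int\phi\,du'_k\wedge d\xi_k=-\int\xi_k\,du_k'\wedge d\phi .$$
Bound the terms containing $d\phi$ or $d^c\phi$ by Cauchy–Schwarz, using $|\xi_k|\le\rho$, (4.5) and (4.7). Bound the terms with $k>j$ directly, using (4.2) and (4.5). For each $\sigma$ this yields
$$\Big|\sum_{k\le j}\int u_k\,dd^c(\xi_k\phi)\Big|\lesssim\tau^{3/2}\Big(\int_{z^{-1}U}\rho\,dd^c\rho\Big)^{1/2}+\sqrt{\lambda_{j+1}\tau}.$$

Let $\beta\to0$. Then $\rho\to|\xi'|$ and $\xi_k\phi\to g_k(\xi)$ uniformly, where $g_k(x)=x_k\langle a,x'\rangle/|x'|$, extended by $0$ where $x'=0$. Hence
$$\Big|\sum_{k\le j}\int u_k\,dd^cg_k(\xi)\Big|\lesssim\tau^{3/2}\Big(\int|\xi'|\,dd^c|\xi'|\Big)^{1/2}+\sqrt{\lambda_{j+1}\tau}.\tag{4.8}$$

Let $\Gamma$ be $\sqrt{\pi/2}$ times the standard Gaussian measure on $(M_j,|\cdot|)$. By rotation invariance,
$$|x'|=\int|\langle m,x\rangle|\,d\Gamma(m),\qquad g_k(x)=\int\big(m_k\langle a,m\rangle-a_k\big)\,|\langle m,x\rangle|\,d\Gamma(m).$$
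The first identity and (4.4) give $\mathbb E\int|\xi'|\,dd^c|\xi'|\lesssim\varepsilon_j$. The second gives
$$\int\big(m_k\langle a,m\rangle-a_k\big)\,d(m)\,d\Gamma(m)=\sum_sg_k(v_s)=(Qa)_k=\delta_{kl}.$$
Combining the second identity with (4.3) and (4.5), we get
$$\mathbb E\Big|\int u_k\,dd^cg_k(\xi)-\delta_{kl}\,\mu(u_k)\Big|\lesssim\sqrt{\varepsilon_j}\,\tau^{3/2}.$$
Averaging (4.8) over $\sigma$ now proves (4.6).

**Step 4: heat flow.** Let $f_\tau(\theta)$ be the convolution of $f$ with the standard Gaussian of $\sum t_k^2\theta_k^2$. Fix a smooth even function $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
$$\chi_\tau=\prod_k\chi(t_k\xi_k),\qquad J(\tau)=\mu(\chi_\tau f_\tau).$$

As $\tau\to0$, $J(\tau)\to\int f\,d\mathrm{Haar}$. At $\tau=\lambda_1$ we have $f_\tau=f*\gamma$ and
$$\mathbb E\,\mu(1-\chi_{\lambda_1})\le2\sum_k\mathbb E\,\mu(\lambda_k|\xi_k|)\lesssim\eta.\tag{4.9}$$
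It therefore suffices to show that $\mathbb E\int_0^{\lambda_1}|J'(\tau)|\,d\tau\lesssim\eta^{1/4}$.

By the heat equation, for $\tau\notin\{\lambda_k\}$,
$$J'(\tau)=\mu(f_\tau\,\partial_\tau\chi_\tau)-\frac1{\tau^2}\sum_{l:\,\lambda_l>\tau}\mu\Big(\frac{\partial u^{(l)}}{\partial\theta_l}\Big),\qquad u^{(l)}=\frac{\chi_\tau}\tau\,\frac{\partial f_\tau}{\partial\theta_l}.$$
Since $\chi_\tau$ is monotone in $\tau$, the first term contributes at most the left side of (4.9).

Each $u^{(l)}$ is adapted. Put $s_k=\sqrt\eta\,\tau/\lambda_k$, and let $j$ be the largest index with $s_j\le1$. Every $l$ with $\lambda_l>\tau$ satisfies $l\le j$. With this $j$, the right side of (4.6) is at most
$$\eta^{1/4}\sum_{k=1}^n\min(s_k,1/s_k)^{1/2}.$$
Each term of the sum has integral $4$ against $d\tau/\tau$ on $(0,\infty)$. This proves the theorem. ∎

## 5. Proof of Theorem A

Put $e=1$ for tori and $e=2$ for abelian varieties.

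**Lemma 5.1.** *Let $X\subset G$ be transverse, of dimension $r\ge1$. Use the height $\hat h_L$, or $h_\Delta$ for a lattice polytope $\Delta$ of dimension $n$. If $\eta>(r+1)\operatorname{ess}(X)$, then $X$ contains a transverse irreducible curve with infinitely many points of height at most $\eta$.*

*Proof.* Let $\overline G$ be the abelian variety, or the projective toric variety of $\Delta$. Let $\bar L$ be the canonical adelic bundle giving the height. After scaling we may assume that $L$ is very ample. The map $[N]$ extends to a finite endomorphism of $\overline G$, and $[N]^*\bar L=N^e\bar L$.

Fix a basis of $H^0(L)$, and consider the sections $s$ whose coordinates are roots of unity. They are Zariski dense. They satisfy $\sum_vn_v\log\sup\|s\|_v\le c$, for a constant $c>0$ independent of $s$.

Let $Y_r$ be the normalization of the closure of $X$. Cut it successively by $[N]^*s_1,\dots,[N]^*s_{r-1}$, for a general tuple of such sections. By Bertini's theorem we get integral varieties $Y_r\supset\dots\supset Y_1$, with $Y_1$ not contained in the boundary.

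By (I), each cut increases the ratio $\bar L^{i+1}|_{Y_i}/\deg Y_i$ by at most $c/N^e$. By (Z), $\operatorname{ess}(Y_1)<\eta$ for large $N$.

It remains to see that the image of $Y_1$ is transverse. In the abelian case, let $B$ be the pull-back of an ample class from a nonzero quotient of $G$. Then $B\cdot Y_1$ is a positive multiple of $B\cdot L^{r-1}\cdot X>0$, so $Y_1$ is not contracted by the quotient map.

In the toric case, the general curve $Y_1$ meets each boundary prime divisor of $Y_r$ at a point lying on no other one. Every nontrivial character is nonconstant on $Y_r$, so it vanishes along one of these divisors. It then has a zero on $Y_1$, and is nonconstant there. ∎

Let $G_c$ be the maximal compact subgroup of $G_\sigma(\mathbb C)$. In the toric case put $D=\operatorname{div}F$. Equip $\operatorname{Lie}G_\sigma$ with a Hermitian norm $|\cdot|_0$ as follows.

* In the abelian case, use $H_{tL}$.
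* In the toric case, take a Euclidean norm $q_0$ whose unit ball contains $\Delta-\Delta$, and put $|\xi+i\theta|_0^2=q_0^*(\xi)^2+q_0^*(\theta)^2$.

This defines an invariant distance on $G_\sigma(\mathbb C)$.

**Lemma 5.2.** *The set $E_\sigma$ of points of $G_c$ at distance at most $1/(216n)$ from $D_\sigma$ has Haar measure at most $1/4$.*

*Proof.* We first choose an entire function $\Phi$ defining the lift of $D$ to the Lie algebra. In the toric case take $\Phi=F\circ\exp$, after dividing $F$ by a monomial so that $0\in\Delta$. In the abelian case take the canonical theta function, for which $\log|\Phi(w)|-\frac\pi2H_D(w,w)$ is periodic.

Let $M(x,\rho)$ be the mean of $\log|\Phi|$ on the sphere of radius $\rho$ about $x$. Put $R=1/216$. Jensen's formula gives
$$W(x):=M(x,2R)-M(x,R)=\int_R^{2R}\vartheta(x,\rho)\,\frac{d\rho}\rho\ \ge0.$$
Here $\vartheta(x,\rho)$ is the area of $\operatorname{div}\Phi$ in the ball $B(x,\rho)$, divided by the volume of a ball of radius $\rho$ in $\mathbb C^{n-1}$. Lelong's inequality says that $\vartheta(x',\rho)\ge1$ if $\Phi(x')=0$.

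A point $x\in E_\sigma$ lies within $R/n$ of a zero. So $\vartheta(x,\rho)\ge(1-1/n)^{2n-2}\ge\exp(-2)$ for $\rho>R$, and
$$W(x)\ge\exp(-2)\log2.$$

We now average $W$ over $G_c$. In the abelian case $H_D\le H_{tL}$, so the average is at most $\frac{3\pi}2R^2$. In the toric case, the Ronkin function $\xi\mapsto\int\log|\Phi(\xi+i\theta)|\,d\mathrm{Haar}(\theta)$ is convex with slopes in $\Delta$. It is therefore $1$-Lipschitz, and the average is at most $R$.

In both cases $\mathrm{Haar}(E_\sigma)\le5R\exp(2)/\log2<1/4$. ∎

**Reductions.** A translate of $-\Delta$ lies in $n\Delta$, so $h_{\Delta-\Delta}\le(n+1)h_\Delta$. In the toric case it therefore suffices to bound the essential minimum for the symmetric height $h_{\Delta-\Delta}$.

Translate $X$ and $D$ by the inverse of a point of $X$ of height at most $\operatorname{ess}(X)+o(1)$. The new essential minimum is at most $4\operatorname{ess}(X)+o(1)$, and $\langle X\rangle$ becomes a subgroup. Restrict $F$, or $D$ and $L$, to this subgroup. Nefness is preserved, and the new Newton polytope lies in the projection of the old one. So we may assume that $X$ is transverse.

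In the toric case, we may also pass to the quotient torus whose characters are the lattice points in the span of $\Delta-\Delta$. So we may assume that $\dim\Delta=n$. By John's theorem, choose $q_0$ with
$$\Delta-\Delta\subset\{q_0\le1\}\subset\sqrt n\,(\Delta-\Delta).$$
Then $2h(x^m)\le\sqrt n\,q_0(m)\,h_{\Delta-\Delta}(x)$ for all $m\in\mathbb Z^n$.

Since $X$ is transverse and lies in a divisor, $\dim X\ge1$. Let $\eta_0$ be any number larger than $\sqrt n(n+1)\operatorname{ess}_{\Delta-\Delta}(X)$ in the toric case, or larger than $t(n+1)\operatorname{ess}_L(X)$ in the abelian case. It suffices to prove that $\eta_0\gtrsim1$.

**Conclusion.** Take the normalization of a curve given by Lemma 5.1. It maps into $D$. For $0<\delta\le1$, we apply Theorem 4.1 with $q=\delta q_0$, or Theorem 3.1 with the class $\delta^{-2}tL$. In both cases the height hypothesis holds with $\eta=\eta_0/\delta^e$.

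Suppose that $\eta\le1$. Choose $\sigma$ uniformly, and then a point according to $\mu_\sigma$. Project it to $G_c$ and translate by an independent vector with law $\gamma$. Call the result $x$.

The initial point lies on $D_\sigma$. The projection and the translation each move it by an expected distance $\lesssim\delta$. So we can fix $\delta=(2n)^{-c}$, with $c$ absolute, such that Markov's inequality gives
$$\operatorname{Prob}(x\in E_\sigma)\ge3/4.$$
The equidistribution theorem with $f_\sigma=\mathbf 1_{E_\sigma}$, together with Lemma 5.2, gives $1/2\lesssim\eta^{1/4}$.

Thus $\eta\gtrsim1$, whether or not $\eta\le1$. Hence $\eta_0=\delta^e\eta\gtrsim1$. ∎

## 6. Proof of Theorem B

Translating as above preserves degrees and multiplies the essential minimum by at most $\max(4,n+1)$, up to an arbitrarily small error. So we may assume that $V$ is a subgroup. Put $p=\dim V$ and $r=\dim X$.

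In the toric case identify $V$ with $\mathbb G_m^p$. The height on $V$ is then $h_Q$, where $Q$ is the convex hull of $0$ and the coordinate characters.

**The first bound.** Let $D\supset X$ be a divisor of $V$ of degree $\omega(X)$, and put $t=p\,\omega(X)/\deg V$.

In the abelian case $H_D\ge0$, and its trace with respect to $H_L$ is $t$. So $tL-D$ is nef on $V$, and Theorem A gives $\operatorname{ess}(X)\gtrsim1/t$.

In the toric case, let $\Delta$ be the Newton polytope of an equation of $D$. Normalize mixed volumes by $\mathrm{MV}(Q,\dots,Q)=\operatorname{vol}Q$. By Bernstein's theorem (see [PS, §2]),
$$\deg V=p!\operatorname{vol}Q,\qquad\deg D=p!\,\mathrm{MV}(\Delta,Q,\dots,Q).$$

Let $a\ne b$ be points of $\Delta$. Let $Q'$ be the orthogonal projection of $Q$ along $a-b$, and let $\ell$ be the length of the longest chord of $Q$ in that direction. By monotonicity,
$$\mathrm{MV}(\Delta,Q,\dots,Q)\ge\frac{|a-b|}p\operatorname{vol}_{p-1}Q'\ge\frac{|a-b|}{p\,\ell}\operatorname{vol}Q.$$
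So $|a-b|\le t\ell$, which means that $\Delta-\Delta\subset t(Q-Q)$. Hence $h_\Delta\le t(p+1)h_Q$, and Theorem A again gives $\operatorname{ess}(X)\gtrsim1/t$.

**The second bound.** By homogeneity we may assume that $L$ is very ample. Let $X_N$ be a component of the preimage of $X$ under $[N]:V\to V$. It is transverse in $V$, and
$$\operatorname{ess}(X_N)=N^{-e}\operatorname{ess}(X),\qquad\deg X_N\le N^{e(p-r)}\deg X.$$

Put $k=\lceil2pN^e(\deg X/\deg V)^{1/(p-r)}\rceil$. By Chardin's bound [Ch], the Hilbert function of $X_N$ in degree $k$ is at most $\binom{k+r}r\deg X_N$. That of $V$ is asymptotic to $k^p\deg V/p!$, which is larger when $N$ is large.

So some form of degree $k$ vanishes on $X_N$ but not on $V$. Theorem A gives $kN^{-e}\operatorname{ess}(X)\gtrsim1$. Let $N\to\infty$. ∎

## 7. Proof of Theorem C

Put $c=4^{-\kappa}/2$, with $\kappa$ as in Theorem A.

**Two variables.** Let $R\in\mathbb Z[x,y]$ be nonzero. Suppose that $k$ of its absolutely irreducible factors, counted with multiplicity, have two-dimensional Newton polygon. We show that $m(R)\ge kc$.

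Let $F$ be such a factor, with polygon $\Delta$ and degree $d$ in $y$. The curve $F=0$ is transverse. By Theorem A, all but finitely many of its points have $h_\Delta\ge c$.

For a root of unity $\zeta$ we have $h_\Delta(\zeta,y)=d\,h(y)$. So for all but finitely many $\zeta$, the polynomial $F(\zeta,\cdot)$ has $d$ nonzero roots whose heights sum to at least $c$.

The Mahler measure of a one-variable integer polynomial is at least the sum of the heights of its roots. Apply this to $\prod_\zeta R(\zeta,y)$, where $\zeta$ runs over the primitive $\ell$-th roots of unity and $\ell$ is a large prime. We get
$$\frac1{\ell-1}\sum_\zeta m(R(\zeta,\cdot))\ge kc.$$
The function $x\mapsto m(R(x,\cdot))$ is upper semicontinuous on the unit circle and has mean $m(R)$. Letting $\ell\to\infty$ gives $m(R)\ge kc$.

**The general case.** Permute the variables so that the Newton polytope of $P$ has two-dimensional projection to the first two coordinates. By Gauss's lemma, $P$ is irreducible in $\mathbb Q(x_3,\dots,x_n)[x_1,x_2]$. Its absolutely irreducible factors are conjugate, so they have the same Newton polygon. This polygon is therefore two-dimensional.

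By the Bertini–Noether theorem, there is a proper closed set $Z\subset\mathbb G_m^{n-2}$, defined over $\mathbb Q$, with the following property. For $\zeta\notin Z$, the polynomial $P(x_1,x_2,\zeta)$ is nonzero and has an absolutely irreducible factor with two-dimensional polygon.

Let $S_N$ be the set of $N$-torsion points outside $Z$. The product $\prod_{\zeta\in S_N}P(x_1,x_2,\zeta)$ has integer coefficients. By the two-variable case,
$$\frac1{\#S_N}\sum_{\zeta\in S_N}m(P(\cdot,\cdot,\zeta))\ge c.$$
The sets $S_N$ equidistribute in $(S^1)^{n-2}$. Upper semicontinuity gives $m(P)\ge c$. ∎
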